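% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}

\define\R{{\Bbb R}}
\define\C{{\Bbb C}}
\define\PP{{\Bbb P}}
\define\tr{\operatorname{tr}}
\define\rank{\operatorname{rank}}
\define\Res{\operatorname{Res}}
\define\pf{\noindent{\bf Proof. }}

\refstyle{A}
\NoBlackBoxes

\topmatter
\title Cup Products on Open K\"ahler Manifolds \endtitle

\toc
\widestnumber\head{III}
\head {} Introduction \endhead
\head I. Preliminaries on logarithmic forms\endhead
 \subhead 1. Pencils \endsubhead
 \subhead 2. Residues \endsubhead
\head II. Balanced inner products\endhead
 \subhead 1. Existence \endsubhead
 \subhead 2. Estimating ranks \endsubhead
\head III. Matrices with one positive eigenvalue\endhead
 \subhead 1. The spherical graph\endsubhead
 \subhead 2. Main theorem\endsubhead
\head IV. Lower bounds for cup products\endhead
\head {} References \endhead
\endtoc

\endtopmatter

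\document

\head Introduction.\endhead

Let $X$ be a Zariski open subset of a compact K\"ahler manifold, for
instance a smooth quasiprojective variety. The kernel of the cup product
$$\wedge^2H^1(X,\C)\to H^2(X,\C)$$
depends only on $\pi_1(X)$, and one would like to know how large it can
be. A map from $X$ onto a curve $C$ puts all of $\wedge^2H^1(C,\C)$, or a
hyperplane in it, into the kernel. Conversely, the lemma of Castelnuovo
and de Franchis says that two independent holomorphic $1$-forms with zero
product come from a curve. This was extended to forms with logarithmic
poles by Arapura \cite{A}, Bauer \cite{Ba} and Catanese \cite{C}.

In the absence of such maps, a dimension count on the Grassmannian shows
that the products of $\bar q$ independent logarithmic $1$-forms span a
space of dimension at least $2\bar q-3$. This is the Castelnuovo-de
Franchis inequality. For compact $X$ there are refinements by Causin and
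Pirola \cite{CP} and by Lazarsfeld and Popa \cite{LP}, and applications to
presentations of the fundamental group by Amor\'os \cite{Am}. For open
surfaces of maximal Albanese dimension, Pardini and Tirabassi \cite{PT}
have recently shown that the logarithmic geometric genus is at least the
logarithmic irregularity minus one, with no hypothesis on maps to curves.
The bounds for the cup product obtained in these ways are linear in the
first Betti number.

Our purpose is to show that linear growth is not the right order unless
nearly all of the first cohomology comes from a single curve. Let
$\beta(X)$ be the largest first Betti number of the base of a pencil on
$X$, and let $\rho(X)$ be the dimension of the space spanned by products
of two logarithmic $1$-forms. The number $\rho(X)$ is a lower bound for
the rank of the cup product and, when $X$ is a surface, for the
logarithmic geometric genus. In chapter IV we prove:

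\proclaim{Theorem} If $n=b_1(X)-\beta(X)$ is at least $3$, then
$$\rho(X)\ge {1\over 6000}\,n(\log n)^2 .$$
\endproclaim

Nothing is assumed about the dimension of $X$ or about its boundary. It
follows that if $\pi_1(X)$ has no nonabelian free quotient and $b_1(X)$ is
large, then in every presentation of this group the relators outnumber the
generators by at least a constant times $b_1(\log b_1)^2$. We also obtain
bounds for the first Betti numbers of finite covers, and an incidence
inequality for plane curves of arbitrary degrees.

We expect the true order of growth to be $n^2$, but we have not been able
to prove this. The obstacle lies with the forms that have poles. For
complements of unions of lines, a quadratic bound is a version of Beck's
theorem \cite{Be}, which holds over $\C$ by \cite{T} and fails in positive
characteristic. Our treatment of the poles uses only the Hodge index
theorem for the boundary components, and we will see that this input cannot
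yield more than $n^{3/2}$. What it does yield is the following statement,
which is the heart of the paper.

\proclaim{Theorem} Let $M$ be a real symmetric matrix with nonnegative
entries off the diagonal and at most one positive eigenvalue. Let
$T\subseteq\ker M$ be a subspace, and for $u,v\in T$ put
$$[u,v]=(u_iv_j-u_jv_i)_{i<j,\ M_{ij}>0}.$$
Suppose that every subspace of $T$ on which this bracket vanishes has
codimension at least $n\ge2$. Then the brackets span a space of dimension
at least $n(\log n)^2/160$.
\endproclaim

The closest earlier results of this kind come from spectral graph theory.
Jiang, Tidor, Yao, Zhang and Zhao \cite{J} showed that the second adjacency
eigenvalue of a connected graph of bounded degree with $N$ vertices has
multiplicity $O(N/\log\log N)$. For regular graphs, McKenzie, Rasmussen and
Srivastava \cite{MRS} improved this to $N/(\log N)^{1/5-o(1)}$. We cannot
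use these results, since we have no control over the degrees, the entries
or even the size of $M$. In the other direction, the second theorem gives
the bound $O(N/(\log N)^2)$, with arbitrary weights (corollary 2.2 of
chapter III).

Here is the plan of the proof. In chapter I, residues are used to pass from
logarithmic forms to the intersection matrix of the boundary. In chapter II
we choose an inner product by minimizing a volume, in the spirit of the
normalizations of Petty \cite{P} and Forster \cite{F}. This reduces the
problem to showing that the product of any two orthonormal forms is small.
In chapter III the kernel of $M$ is used to draw the graph of $M$ on a
sphere, as in the work of Lov\'asz and Schrijver \cite{LS}. The index
theorem then becomes a Poincar\'e inequality. The relation between the
index theorem and the spectrum of such a graph appears in Babaee and Huh
\cite{BH}, and the corresponding operator for mixed volumes in Shenfeld and
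van Handel \cite{SH}. We apply the inequality to the length of a pair of
kernel vectors, multiplied by a logarithmic cutoff. This step can be viewed
as a quantitative counterpart of Gromov's observation \cite{G} that exact
square integrable holomorphic $1$-forms on an infinite cover have zero
product.

\subhead Notation and terminology\endsubhead

We write $X=\bar X-D$, where $\bar X$ is a connected compact K\"ahler
manifold of dimension $d$ with K\"ahler form $\omega$, and
$D=D_1+\dots+D_k$ is a possibly empty divisor with simple normal crossings.

A {\it pencil} is a surjective holomorphic map $f\colon X\to C$ onto a
smooth algebraic curve which, after blowing up $\bar X$ over $D$, extends to
a map with connected fibers onto the smooth completion $\bar C$. These are
the admissible maps of \cite{A}. A pencil is surjective on fundamental
groups, so $b_1(C)\le b_1(X)$. We set $\beta(X)=0$ if there are no pencils.
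When $X$ is a curve we have $\beta(X)=b_1(X)$, so we assume from now on that
$d\ge2$.

A subspace is {\it isotropic} for an alternating product if the product
vanishes identically on it. Eigenvalues are counted with multiplicity, and
logarithms are natural.

\head I. Preliminaries on Logarithmic Forms.\endhead

\subhead 1. Pencils\endsubhead

We will use the following facts from mixed Hodge theory \cite{D, 3.2},
which hold for K\"ahler compactifications with the same proofs. Global
logarithmic forms are closed, and taking cohomology classes gives an
isomorphism
$$H^0(\bar X,\Omega^p_{\bar X}(\log D))\cong F^pH^p(X,\C).$$
Let
$$V=H^0(\bar X,\Omega^1_{\bar X}),\qquad T=F^1H^1(X,\C)\cap H^1(X,\R).$$
Then
$$H^1(X,\C)=V\oplus\bar V\oplus T_{\C},\qquad
H^0(\bar X,\Omega^1_{\bar X}(\log D))=V\oplus T_{\C}$$
(see \cite{A, II.1.1}). Thus $b_1(X)=2q+t$, where $q=\dim_{\C}V$ and
$t=\dim_{\R}T$. By definition, $\rho(X)$ is the rank of
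$$\wedge^2(V\oplus T_{\C})\to H^0(\bar X,\Omega^2_{\bar X}(\log D)).$$

\proclaim{Proposition 1.1} (Arapura \cite{A, V.1.3}) If $I$ is an isotropic
space of logarithmic $1$-forms with $\dim I\ge2$, then there is a pencil
$f\colon X\to C$ such that every element of $I$ is the pullback of a
logarithmic form on $C$.
\endproclaim

The cited result, applied to the trivial line bundle, gives a pencil from
which one chosen nonzero form $\theta\in I$ is pulled back. The same pencil
works for the others. Indeed, any $\alpha\in I$ equals $h\theta$ for a
meromorphic function $h$, and $dh\wedge\theta=0$ because both forms are
closed. So $h$ is constant on the general fiber, and $\alpha$ is the
pullback of a meromorphic form on $\bar C$. A pole of this form on $C$ would
give a pole of $\alpha$ on $X$, and a multiple pole would give a multiple
pole of $\alpha$. Hence the form is logarithmic.

\proclaim{Corollary 1.2} Let $I\subseteq V$ be a complex subspace and
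$I'\subseteq T$ a real subspace. If $I\oplus I'_{\C}$ is isotropic, then
$$2\dim I+\dim I'\le\beta(X)+2.$$
\endproclaim

\pf This is clear if $\dim I+\dim I'\le1$. Otherwise the proposition gives
a pencil such that $f^*H^1(C,\C)$ contains $I\oplus I'_{\C}$. Since
$f^*H^1(C,\C)$ is stable under conjugation, it also contains $\bar I$.

\proclaim{Lemma 1.3} Let $I_1$ and $I_2$ be isotropic spaces of logarithmic
$1$-forms whose sum is not isotropic. Then
$\rho(X)\ge\dim I_1\cdot\dim I_2$.
\endproclaim

\pf Choose $\alpha_i\in I_i$ and a point of $X$ where
$\alpha_1\wedge\alpha_2\ne0$. Near this point there are coordinates with
$\alpha_1=dz_1$ and $\alpha_2=dz_2$. An element of $I_i$ is a closed
multiple of $dz_i$, so it has the form $a(z_i)dz_i$. Multiplication is
injective on the tensor product of a space of functions of $z_1$ with a
space of functions of $z_2$. Therefore $I_1\otimes I_2$ injects into the
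space of $2$-forms.

\subhead 2. Residues\endsubhead

A {\it Lorentzian pair} $(M,T)$ consists of:

1) a real symmetric $k\times k$ matrix $M$ which has at most one positive
eigenvalue and satisfies $M_{ij}\ge0$ for $i\ne j$;

2) a subspace $T\subseteq\ker M\subseteq\R^k$.

\noindent The {\it graph} of $M$ has vertices $1,\dots,k$, with an edge
joining $i\ne j$ when $M_{ij}>0$. The {\it bracket} $[u,v]$ of $u,v\in T$
assigns the number $u_iv_j-u_jv_i$ to each edge $i<j$. We write
$\rho(M,T)$ for the dimension of the span of all brackets.

\proclaim{Lemma 2.1} The number $\rho(M,T)$ is at most the first Betti
number of the graph of $M$.
\endproclaim

\pf We have $\sum_jM_{ij}(u_iv_j-u_jv_i)=0$ for each $i$. So multiplication
by the weights $M_{ij}$ embeds the span of the brackets in the space of
$1$-cycles.
\bigskip

Let us return to $X$. For $\theta\in T$, let $u_i(\theta)$ be its integral
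over a small loop around $D_i$. This is a real number, equal to
$2\pi\sqrt{-1}\Res_{D_i}\theta$. The Gysin sequence
$$0\to H^1(\bar X,\R)\to H^1(X,\R)\to\R^k\to H^2(\bar X,\R)$$
identifies $T$ with the space of vectors $u$ such that $\sum u_i[D_i]=0$.
Put
$$M_{ij}=\int_{\bar X}[D_i]\cup[D_j]\cup[\omega]^{d-2}.$$

\proclaim{Proposition 2.2} With these choices $(M,T)$ is a Lorentzian pair,
and $\rho(M,T)\le\rho(X)$. A subspace of $T$ is isotropic for the bracket if
and only if it is isotropic for the wedge product.
\endproclaim

\pf For $i\ne j$, the number $M_{ij}$ is positive if $D_i$ meets $D_j$, and
zero otherwise. The Hodge index theorem on $H^{1,1}(\bar X,\R)$ shows that
$M$ has at most one positive eigenvalue. Clearly $T\subseteq\ker M$.

Up to a nonzero constant, the double residue of $\theta\wedge\theta'$ along
any component of $D_i\cap D_j$ is
$u_i(\theta)u_j(\theta')-u_j(\theta)u_i(\theta')$. So the bracket factors
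through the wedge product. This gives the inequality and one of the
implications.

Conversely, suppose that all the double residues of $\theta\wedge\theta'$
vanish. Then its class lies in $W_3H^2(X,\C)$. The class is real, so it also
lies in $F^2\cap\bar F^2$. But $F^2\cap\bar F^2=0$ in a pure Hodge structure
of weight at most $3$. Applying this to $Gr^W_3$ and then to $W_2$ shows
that the class is zero. Therefore the form is zero.

\head II. Balanced Inner Products.\endhead

In this chapter $E$ denotes a finite dimensional real or complex vector
space. Later it will be either $T$ or $V$. We first look for an inner
product in which no direction contributes too much to a given volume, and
then explain how such an inner product can be used to bound a rank.

\subhead 1. Existence\endsubhead

Let $\Cal P$ be the cone of nonnegative quadratic (respectively hermitian)
forms on $E^*$. Its elements are the sums $g=\sum|u_a|^2$ with $u_a\in E$.
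If $g$ is positive definite, it induces a dual norm $\|\ \|_g$ on $E$, and
$g=\sum|u_a|^2$ for any orthonormal basis $u_a$.

\proclaim{Lemma 1.1} Let $A\colon\Cal P\to[0,\infty)$ be continuous,
homogeneous of degree one, nondecreasing, and differentiable on the interior
of $\Cal P$. Suppose that $\dim E=\kappa+n$ with $n\ge1$, and that $A(g)>0$
whenever $\rank g>\kappa$. Then for every real $m$ with $n-1<m<n$ there is a
positive definite $g$ such that
$${d\over d\epsilon}\Big|_{\epsilon=0}\log A(g+\epsilon|u|^2)
\le{\|u\|_g^2\over m}$$
for all $u\in E$.
\endproclaim

\pf Fix a positive definite form $g_0$, and compute eigenvalues and
determinants relative to it. We will minimize
$$F(g)=A(g)^m/\det g$$
over the positive definite forms $g\le g_0$.

Let $1\ge\lambda_1\ge\dots\ge\lambda_{\kappa+n}=\lambda$ be the eigenvalues
of such a form. Then $g\ge\lambda_{\kappa+1}p$, where $p$ is the form of an
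orthogonal projection of rank $\kappa+1$. These projections make up a
compact set on which $A$ is positive. Hence $A(g)\ge c\lambda_{\kappa+1}$,
with $c>0$ independent of $g$. On the other hand
$\det g\le\lambda_{\kappa+1}^{n-1}\lambda$. Therefore
$$F(g)\ge c^m\lambda_{\kappa+1}^{m-n+1}\lambda^{-1}\ge c^m\lambda^{m-n}.$$
This tends to infinity as $\lambda\to0$, so the minimum is attained at a
positive definite $g$.

For small $\epsilon>0$ the form $g-\epsilon|u|^2$ is a competitor, and its
determinant is $(1-\epsilon\|u\|_g^2)\det g$. The lemma follows by
differentiating $\log F(g-\epsilon|u|^2)$ at $\epsilon=0$.

\subhead 2. Estimating ranks\endsubhead

Fix an inner product on $E$. A {\it unit bivector} is an element
$u\wedge v\in\wedge^2E$ with $u,v$ orthonormal. We normalize the inner
product on $\wedge^2E$ so that these have length one.

\proclaim{Lemma 2.1} Let $\nu$ be a nonzero finite positive measure on the
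set of unit bivectors, and let
$$R(\phi)=\int|\langle\phi,\sigma\rangle|^2\,d\nu(\sigma).$$
If $R(\sigma)\le\delta\tr R$ for every unit bivector $\sigma$, then
$\rank R\ge1/\delta$.
\endproclaim

\pf Regard $R$ as a selfadjoint operator. Its trace is the mass of $\nu$,
and
$$\tr R^2=\int R(\sigma)\,d\nu(\sigma)\le\delta(\tr R)^2.$$
The Cauchy-Schwarz inequality gives $(\tr R)^2\le\rank R\cdot\tr R^2$.

\head III. Matrices with One Positive Eigenvalue.\endhead

Throughout this chapter $(M,T)$ is a Lorentzian pair. We will attach to it a
weighted union of great circle arcs on which the elements of $T$ are first
eigenfunctions. The second theorem of the introduction will come from a
single test function on this space.

\subhead 1. The spherical graph\endsubhead

Let $p_i\in T^*$ be the $i$th coordinate, so that $u(p_i)=u_i$. The
inclusion $T\subseteq\ker M$ says that
$$\sum_jM_{ij}p_j=0\quad\text{for all }i.\tag1$$
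Call an edge $e=\{i,j\}$ {\it proper} if $p_i\wedge p_j\ne0$. By duality,
$\rho(M,T)$ is the dimension of the span of the bivectors $p_i\wedge p_j$ of
the proper edges. We assume that there is at least one such edge.

Choose an inner product $g$ on $T^*$, and let $S$ be its unit sphere. Set
$x_i=p_i/|p_i|$ when $p_i\ne0$. To a proper edge $e$ we attach the shorter
great circle arc $\gamma_e\colon[0,\ell_e]\to S$ from $x_i$ to $x_j$,
parametrized by length, together with the weight
$$w_e=M_{ij}|p_i\wedge p_j|=M_{ij}|p_i||p_j|\sin\ell_e.$$
Note that $0<\ell_e<\pi$. For a function $h$ on the disjoint union of the
arcs we write
$$\int h=\sum_ew_e\int_0^{\ell_e}h\,ds,$$
and a prime denotes differentiation along the arcs. For Lipschitz functions
on $S$ define
$$Q(f,h)=\int(fh-f'h'),\qquad Q(f)=Q(f,f).$$
Elements of $T$ will be viewed as linear functions on $S$.

\proclaim{Lemma 1.1} If $u\in T$, then $Q(u,f)=0$ for every Lipschitz
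function $f$. In particular $\int u^2=\int(u')^2$.
\endproclaim

\pf Let $\tau_{e,i}$ be the unit tangent vector at $x_i$ which points into
the arc $e=\{i,j\}$. Then $w_e\tau_{e,i}$ is the component of
$M_{ij}|p_i|p_j$ perpendicular to $p_i$. This component is zero for those
$j$ which are not joined to $i$ by a proper edge. So (1) gives
$$\sum_{e\ni i}w_e\tau_{e,i}=0.$$
Since $u''=-u$ on every arc, integration by parts yields
$$Q(u,f)=\sum_{p_i\ne0}f(x_i)\sum_{e\ni i}w_e\,u(\tau_{e,i})=0.$$

\proclaim{Proposition 1.2} For every Lipschitz function $f$ on $S$,
$$Q(f)\cdot\int1\le\Big(\int f\Big)^2.$$
\endproclaim

\pf Set $f_i=|p_i|f(x_i)$ if $p_i\ne0$, and $f_i=0$ otherwise. We claim that
$$Q(f)\le\sum_{i,j}M_{ij}f_if_j.\tag2$$

Consider a proper edge $e=\{i,j\}$, and put $a=f(x_i)$ and $b=f(x_j)$. As
$\ell_e<\pi$, there is a solution of $h''=-h$ on the arc with end values $a$
and $b$. The difference $f-h$ vanishes at both ends. It is therefore
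orthogonal to $h$ for the form $\int_0^{\ell_e}(fh-f'h')\,ds$, and its
square for this form is nonpositive by Wirtinger's inequality. So the
contribution of $e$ to $Q(f)$ is at most
$$w_e\int_0^{\ell_e}(h^2-(h')^2)\,ds
=w_e\,{2ab-(a^2+b^2)\cos\ell_e\over\sin\ell_e}.$$
The right side equals
$$M_{ij}\Big(2f_if_j-\langle p_i,p_j\rangle
\Big({f_i^2\over|p_i|^2}+{f_j^2\over|p_j|^2}\Big)\Big).\tag3$$

Expression (3) makes sense for any $i\ne j$ with $p_i$ and $p_j$ nonzero. It
vanishes if $M_{ij}=0$ or $x_i=x_j$. If $x_i=-x_j$, it equals
$M_{ij}|p_i||p_j|(a+b)^2\ge0$. Thus $Q(f)$ is at most the sum of (3) over
all such unordered pairs. By (1),
$$\sum_{j\ne i}M_{ij}\langle p_i,p_j\rangle=-M_{ii}|p_i|^2,$$
so this sum is the right side of (2). The claim is proved.

It follows from (2) that $Q$ is not positive definite on any two dimensional
space of functions. Since $Q(1)=\int1>0$, we obtain
$Q(f)Q(1)\le Q(f,1)^2$, and this is the assertion.
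\bigskip

We now let the inner product vary. Write $A(g)=\int1=\sum w_e\ell_e$ for the
total mass. We extend $A$ to all of $\Cal P$ by the same formula, with the
understanding that an edge contributes zero if $|p_i\wedge p_j|_g=0$.

\proclaim{Lemma 1.3} The function $A$ is continuous, homogeneous of degree
one and nondecreasing. It is smooth at every positive definite $g$, and
there
$${d\over d\epsilon}\Big|_{\epsilon=0}A(g+\epsilon u^2)=\int(u')^2.$$
If the isotropic subspaces of $T$ have dimension at most $\kappa$, then
$A(g)>0$ whenever $\rank g>\kappa$.
\endproclaim

\pf Homogeneity is clear. The angle $\ell_e$ is bounded, and it is
continuous wherever $w_e\ne0$, so $A$ is continuous.

Put $y(\xi)=(1-\xi)p_i+\xi p_j$. The element of arc length of $y/|y|$ is
$|p_i\wedge p_j|\,|y|^{-2}d\xi$, hence
$$w_e\ell_e=M_{ij}\int_0^1{|p_i\wedge p_j|^2\over|y(\xi)|^2}\,d\xi.$$
When $g$ is replaced by $g+\epsilon u^2$, the numerator is multiplied by
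$1+\epsilon(u^2+(u')^2)$ and the denominator by $1+\epsilon u^2$. Here $u$
and $u'$ are evaluated at $y/|y|$. This gives the formula for the
derivative. As the derivative is nonnegative, $A$ is nondecreasing on the
interior of $\Cal P$, and so everywhere by continuity.

Finally, let $g=\sum u_a^2$ with more than $\kappa$ independent terms. Some
bracket $[u_a,u_b]$ is nonzero on some edge $\{i,j\}$. Then
$|p_i\wedge p_j|_g>0$, and so $A(g)>0$.

\subhead 2. Main theorem\endsubhead

\proclaim{Theorem 2.1} Let $(M,T)$ be a Lorentzian pair and let $n\ge2$ be
an integer. If every isotropic subspace of $T$ has codimension at least $n$,
then
$$\rho(M,T)\ge{1\over160}\,n(\log n)^2.$$
\endproclaim

\pf Fix $m$ with $n-1<m<n$. By lemma 1.3 we can apply lemma 1.1 of chapter
II to the function $A$. Let $g$ be the resulting inner product. After
multiplying $M$ by a positive constant, we can assume that $\int1=1$. Lemmas
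1.1 and 1.3 then give
$$\int u^2=\int(u')^2\le{1\over m}\tag4$$
for every unit vector $u\in T$.

Let $u,v\in T$ be orthonormal, and set
$$r=\sqrt{u^2+v^2},\qquad J=uv'-vu'.$$
Then $r\le1$ on $S$. Wherever $r\ne0$ we have
$$(u')^2+(v')^2=(r')^2+{J^2\over r^2}.\tag5$$
Our aim is to bound $\int J^2$. The inequalities (4) alone give $2/m$, and we
will gain a factor of order $(\log m)^2$.

Put $\eta=m^{-1/3}$ and $L=\log(1/\eta)=(\log m)/3$. Define a Lipschitz
function $\chi\colon S\to[0,1]$ by
$$\chi=\cases L^{-1}\log(r/\eta)&\text{if $r\ge\eta$}\\
0&\text{otherwise.}\endcases$$
By lemma 1.1,
$$Q(\chi u)=Q(u,\chi^2u)-\int u^2(\chi')^2=-\int u^2(\chi')^2,$$
and the same holds for $v$. The identity (5), applied to the pair
$\chi u,\chi v$, now gives
$$Q(\chi r)=Q(\chi u)+Q(\chi v)+\int{\chi^2J^2\over r^2}
=\int{\chi^2J^2\over r^2}-\int r^2(\chi')^2.$$
Therefore, by proposition 1.2,
$$\int{\chi^2J^2\over r^2}\le\int r^2(\chi')^2+\Big(\int\chi r\Big)^2.$$
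We have $r^2(\chi')^2\le(r')^2/L^2$ almost everywhere, and
$\chi r\le r^2/\eta$. With (4) and (5), this yields
$$\int{\chi^2J^2\over r^2}\le{2\over mL^2}+{4\over m^2\eta^2}.\tag6$$

On the set where $r^2\ge\eta$ we have $\chi\ge1/2$, so that
$J^2\le4\chi^2J^2/r^2$. On the complementary set we have
$J^2\le\eta((u')^2+(v')^2)$. Combining these with (4) and (6), we find
$$\int J^2\le{8\over mL^2}+{16\over m^2\eta^2}+{2\eta\over m}
={72\over m(\log m)^2}+{18\over m^{4/3}}.$$
The maximum of $m^{-1/3}(\log m)^2$ for $m>1$ is $36/e^2$, and
$18\cdot36/e^2<88$. Thus
$$\int J^2\le{160\over m(\log m)^2}.\tag7$$

Identify $T$ with $T^*$ by means of $g$, and let $\sigma_e$ be the unit
bivector $\gamma_e\wedge\gamma_e'$. It is constant along the arc and
proportional to $p_i\wedge p_j$. On this arc
$J=\langle u\wedge v,\sigma_e\rangle$. Consider the form
$$R(\phi)=\sum_ew_e\ell_e\langle\phi,\sigma_e\rangle^2.$$
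It has trace $1$ and rank $\rho(M,T)$, and (7) bounds its value on every
unit bivector. By lemma 2.1 of chapter II,
$\rho(M,T)\ge m(\log m)^2/160$. Now let $m$ tend to $n$.
\bigskip

The next corollary is not needed in chapter IV. We include it for comparison
with \cite{J} and \cite{MRS}, and because its proof shows the limits of the
theorem. The argument with supports is essentially that of van der Holst
\cite{H}.

\proclaim{Corollary 2.2} Let $G$ be a connected graph with $e\ge2$ edges and
maximal degree $\Delta$. Let $B$ be a real symmetric matrix, with arbitrary
diagonal, whose other entries are positive on the edges of $G$ and zero
elsewhere. Then the second largest eigenvalue of $B$ has multiplicity at
most
$$\Delta+{640\,e\over(\log e)^2}.$$
\endproclaim

\pf The largest eigenvalue is simple, by the theorem of Perron and
Frobenius. So subtracting the second eigenvalue from the diagonal of $B$
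gives a matrix $M$ with exactly one positive eigenvalue. Let $T=\ker M$. We
claim that an isotropic subspace $I\subseteq T$ has dimension at most
$\Delta$.

Let $S_1,\dots,S_h$ be the components of the subgraph induced on the
vertices where $I$ does not vanish. The restriction of $I$ to each $S_a$ has
dimension one, so $\dim I\le h$. We can assume that $h\ge2$. Choose $u\in I$
with no zeros on these components. Let $y_a$ be its restriction to $S_a$,
extended by zero, and let $z_a=|y_a|$. Then
$$z_a^tMz_a\ge y_a^tMy_a=y_a^tMu=0,\qquad z_a^tMz_b=0\quad(a\ne b).$$
Since $G$ is connected, each $S_a$ has a neighbor outside $\bigcup S_b$, and
$Mz_a$ is positive there. Thus the $z_a$ have nonzero images in the
Lorentzian space $\R^k/\ker M$. These images are mutually orthogonal and
have nonnegative squares, so they are proportional. The vectors $Mz_a$ are
therefore proportional as well. It follows that an outside neighbor of $S_1$
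is adjacent to every $S_a$. So $h\le\Delta$, which proves the claim.

Put $n=\dim T-\Delta$. If $n\le\sqrt e$ there is nothing more to prove.
Otherwise the theorem gives $n(\log e)^2/4\le n(\log n)^2\le160\,e$.

\proclaim{Remark} The lower bound in theorem 2.1 cannot be replaced by
anything of larger order than $n^{3/2}$.
\endproclaim

To see this, let $G$ be the incidence graph of the projective plane over a
field with $p$ elements. It has degree $p+1$ and $(p+1)(p^2+p+1)$ edges. Its
second eigenvalue $\sqrt p$ has multiplicity $p^2+p$. By the claim above,
the hypothesis of the theorem holds with $n=p^2-1$.

\head IV. Lower Bounds for Cup Products.\endhead

We return to the notation of chapter I. The forms without poles are easier
to handle than the others, because their products are square integrable and
no cutoff is required.

\proclaim{Lemma 1.1} If every isotropic subspace of $V$ has codimension at
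least $n\ge1$, then $\rho(X)\ge n^2/4$.
\endproclaim

\pf For closed real $(1,1)$-forms on $\bar X$, write
$a\cdot b=\int a\wedge b\wedge\omega^{d-2}$. For $\alpha\in V$ put
$N_\alpha=\sqrt{-1}\,\alpha\wedge\bar\alpha$. Define a hermitian form on
$\wedge^2V$ by
$$R(\phi)=\int_{\bar X}\phi\wedge\bar\phi\wedge\omega^{d-2},$$
where on the right $\phi$ stands for the corresponding $2$-form. Then
$\rank R\le\rho(X)$ and $N_\alpha\cdot N_{\alpha'}=R(\alpha\wedge\alpha')$.

In a unitary tangent frame $e_1,\dots,e_d$, the integrand is a positive
constant times $\sum_{a<b}|\phi(e_a,e_b)|^2\omega^d$. Each functional
$\phi\mapsto\phi(e_a,e_b)$ is a decomposable element of $\wedge^2V^*$. So
$R$ has the form required in lemma 2.1 of chapter II, for any inner product
on $V$.

For $g=\sum|\alpha_a|^2$, set $N_g=\sum N_{\alpha_a}$ and
$A(g)=(N_g\cdot N_g)^{1/2}$. Since
$$A(g)^2=2\sum_{a<b}R(\alpha_a\wedge\alpha_b),$$
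lemma 1.1 of chapter II applies to $A$. Given $n-1<m<n$, we obtain an inner
product $g$ such that $N_\alpha\cdot N_g\le A(g)^2/m$ for all unit vectors
$\alpha$. For this inner product $\tr R=A(g)^2/2$. If $\alpha$ and $\alpha'$
are orthonormal, the Hodge index theorem gives
$$2R(\alpha\wedge\alpha')=(N_\alpha+N_{\alpha'})^2
\le{((N_\alpha+N_{\alpha'})\cdot N_g)^2\over A(g)^2}
\le{8\over m^2}\tr R.$$
Therefore $\rank R\ge m^2/4$, and we let $m$ tend to $n$.

\proclaim{Theorem 1.2} If $n=b_1(X)-\beta(X)\ge3$, then
$\rho(X)\ge n(\log n)^2/6000$.
\endproclaim

\pf By corollary 1.2 of chapter I, the space $V\oplus T_{\C}$ is not
isotropic. So $\rho(X)\ge1$, which is enough when $n<8$. Assume that
$n\ge8$. Let $I\subseteq V$ and $I'\subseteq T$ be isotropic subspaces of
the largest possible dimensions $\kappa$ and $\kappa'$.

Suppose first that $t-\kappa'\ge n/4$. By proposition 2.2 of chapter I and
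theorem 2.1 of chapter III,
$$\rho(X)\ge{1\over160}\cdot{n\over4}\Big(\log{n\over4}\Big)^2
\ge{n(\log n)^2\over5760},$$
because $\log(n/4)\ge(\log n)/3$.

Next suppose that $q-\kappa\ge n/8$. Then lemma 1.1 gives
$\rho(X)\ge n^2/256$. This suffices, since $(\log n)^2\le n$.

In the remaining case
$$2\kappa+\kappa'>2q+t-{n\over2}=\beta(X)+{n\over2}.$$
Corollary 1.2 of chapter I shows that $I\oplus I'_{\C}$ is not isotropic.
Applied to $I$ and $I'$ separately, it also shows that $2\kappa$ and
$\kappa'$ are at most $\beta(X)+2$. So each of these two numbers exceeds
$n/2-2\ge n/4$. By lemma 1.3 of chapter I,
$\rho(X)\ge\kappa\kappa'\ge n^2/32$.

\proclaim{Corollary 1.3} Let $n=b_1(X)-\beta(X)\ge3$. If $\pi_1(X)$ has a
presentation with $a$ generators and $r$ relators, then
$$r-a\ge{1\over6000}\,n(\log n)^2-b_1(X).$$
If $\pi_1(X)$ has no nonabelian free quotient, then $n\ge b_1(X)-2$.
\endproclaim

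\pf The cup product on $H^1(X,\C)$ factors through $H^2(\pi_1(X),\C)$, which
injects into the second cohomology of the presentation complex $K$. Hence
$b_2(K)\ge\rho(X)$. Computing the Euler characteristic of $K$ gives
$r-a=b_2(K)-b_1(X)$.

For the last statement, note that the fundamental group of a curve with
$b_1\ge3$ maps onto a free group of rank two. So the hypothesis forces
$\beta(X)\le2$.

\proclaim{Corollary 1.4} There is a constant $c_X$ such that every connected
unramified cover $Y\to X$ of degree $N\ge2$, Galois or not, satisfies
$$b_1(Y)\le\beta(Y)+c_X{N\over(\log N)^2}.$$
\endproclaim

\pf The cover extends to a finite branched cover of $\bar X$, and this has a
K\"ahler resolution. So the theorem applies to $Y$. As $X$ has the homotopy
type of a finite complex, we have $\rho(Y)\le b_2(Y)\le cN$ for a constant
$c$ depending only on $X$. Put $n=b_1(Y)-\beta(Y)$. Then either
$n\le\max(2,\sqrt N)$, or else $n(\log N)^2\le24000\,cN$.
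\bigskip

Our last application concerns plane curves. Many members of one pencil can
meet in very few points. The following inequality says that otherwise the
number of incidences grows faster than the number of curves, whatever their
degrees and singularities may be.

\proclaim{Corollary 1.5} Let $Z\subset\PP^2$ be a reduced curve with $h$
irreducible components, and let $r_x$ be the number of local branches of $Z$
at $x$. Let $s\ge2$, and suppose that no linear pencil with irreducible
general member has more than $s$ members supported in $Z$. If $n=h-s\ge2$,
then
$$\sum_{x\in Z}(r_x-1)\ge h-1+{1\over160}\,n(\log n)^2.$$
\endproclaim

\pf Let $X=\PP^2-Z$, and let $\bar X$ be an embedded resolution of $Z$. Then
$q=0$ and $t=h-1$. The base of a pencil on $X$ is $\PP^1$ with at most $s$
points removed. By propositions 1.1 and 2.2 of chapter I, an isotropic
subspace of $T$ therefore has dimension at most $s-1$. So theorem 2.1 of
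chapter III gives $\rho(M,T)\ge n(\log n)^2/160$.

By lemma 2.1 of chapter I, $\rho(M,T)$ is at most the first Betti number of
the dual graph of $D$. Contract the tree of exceptional curves over each
singular point of $Z$. The result is a connected graph with a vertex for
each component, a vertex for each singular point, and an edge for each
branch at a singular point. Its first Betti number is $\sum(r_x-1)-h+1$.

\widestnumber\key{MRS}

\Refs

\ref\key Am
\by J. Amor\'os
\paper On the Malcev completion of K\"ahler groups
\jour Comment. Math. Helv. \vol 71 \yr 1996 \pages 192-212
\endref

\ref\key A
\by D. Arapura
\paper Geometry of cohomology support loci for local systems I
\jour J. Algebraic Geom. \vol 6 \yr 1997 \pages 563-597
\endref

\ref\key BH
\by F. Babaee, J. Huh
\paper A tropical approach to a generalized Hodge conjecture for positive
currents
\jour Duke Math. J. \vol 166 \yr 2017 \pages 2749-2813
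\endref

\ref\key Ba
\by I. Bauer
\paper Irrational pencils on non-compact algebraic manifolds
\jour Internat. J. Math. \vol 8 \yr 1997 \pages 441-450
\endref

\ref\key Be
\by J. Beck
\paper On the lattice property of the plane and some problems of Dirac,
Motzkin and Erd\H os in combinatorial geometry
\jour Combinatorica \vol 3 \yr 1983 \pages 281-297
\endref

\ref\key C
\by F. Catanese
\paper Fibred surfaces, varieties isogenous to a product and related moduli
spaces
\jour Amer. J. Math. \vol 122 \yr 2000 \pages 1-44
\endref

\ref\key CP
\by A. Causin, G. P. Pirola
\paper Hermitian matrices and cohomology of K\"ahler varieties
\jour Manuscripta Math. \vol 121 \yr 2006 \pages 157-168
\endref

\ref\key D
\by P. Deligne
\paper Th\'eorie de Hodge II
\jour Publ. IHES \vol 40 \yr 1971 \pages 5-57
\endref

\ref\key F
\by J. Forster
\paper A linear lower bound on the unbounded error probabilistic
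communication complexity
\jour J. Comput. System Sci. \vol 65 \yr 2002 \pages 612-625
\endref

\ref\key G
\by M. Gromov
\paper Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne
\jour C. R. Acad. Sci. Paris \vol 308 \yr 1989 \pages 67-70
\endref

\ref\key H
\by H. van der Holst
\paper A short proof of the planarity characterization of Colin de
Verdi\`ere
\jour J. Combin. Theory Ser. B \vol 65 \yr 1995 \pages 269-272
\endref

\ref\key J
\by Z. Jiang, J. Tidor, Y. Yao, S. Zhang, Y. Zhao
\paper Equiangular lines with a fixed angle
\jour Ann. Math. \vol 194 \yr 2021 \pages 729-743
\endref

\ref\key LP
\by R. Lazarsfeld, M. Popa
\paper Derivative complex, BGG correspondence, and numerical inequalities
for compact K\"ahler manifolds
\jour Inv. Math. \vol 182 \yr 2010 \pages 605-633
\endref

\ref\key LS
\by L. Lov\'asz, A. Schrijver
\paper On the null space of a Colin de Verdi\`ere matrix
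\jour Ann. Inst. Fourier \vol 49 \yr 1999 \pages 1017-1026
\endref

\ref\key MRS
\by T. McKenzie, P. Rasmussen, N. Srivastava
\paper Support of closed walks and second eigenvalue multiplicity of graphs
\inbook Proc. 53rd ACM Symposium on Theory of Computing
\yr 2021 \pages 396-407
\endref

\ref\key PT
\by R. Pardini, S. Tirabassi
\paper Numerical inequalities for quasi-projective surfaces
\paperinfo arXiv:2603.27596 \yr 2026
\endref

\ref\key P
\by C. M. Petty
\paper Surface area of a convex body under affine transformations
\jour Proc. AMS \vol 12 \yr 1961 \pages 824-828
\endref

\ref\key SH
\by Y. Shenfeld, R. van Handel
\paper The extremals of Minkowski's quadratic inequality
\jour Duke Math. J. \vol 171 \yr 2022 \pages 957-1027
\endref

\ref\key T
\by C. T\'oth
\paper The Szemer\'edi-Trotter theorem in the complex plane
\jour Combinatorica \vol 35 \yr 2015 \pages 95-126
\endref

\endRefs
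\enddocument
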